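\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Long--time limits of type--III Ricci flows via a weighted Bochner formula}
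\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that type--III Ricci flows on closed manifolds of any dimension are modelled on expanding Ricci solitons. If the diameter is $O(\sqrt t)$, every blow--down limit is an expanding soliton, as Lott showed in dimension three. With no assumption on the diameter, the same holds at most points and scales. The proof combines a weighted Bochner formula for the collapsing directions with a count of short geodesic loops.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $M^n$ be a closed connected manifold and let $g(t)$, $t\in[0,\infty)$, solve the Ricci flow equation $\partial_tg=-2\Ric$. The solution is of \emph{type III} if, for some constant $K$,
\[
|\operatorname{Rm}|\le K/t .
\]
The metrics $t^{-1}g(t)$ then have bounded curvature, but they may collapse. Given $x_\kappa\in M$ and $t_\kappa\to\infty$, we therefore pull $t_\kappa^{-1}g(t_\kappa)$ back, by its exponential map at $x_\kappa$, to a ball $B_\varrho\subset\rr^n$ of small radius $\varrho=\varrho(n,K)$. By Shi's estimates a subsequence converges smoothly to a metric $h$, which we call a \emph{blow--down limit}. These limits are the charts of the limit groupoids of J. Lott, \cite{L1}. We say that $h$ is an \emph{expanding soliton} if there is a vector field $W$ on $B_\varrho$ with
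\begin{equation}\label{sol}
\Ric_h+\tfrac12\cL_Wh=-\tfrac12h .
\end{equation}

A basic problem on the long--time behavior of the flow, which originates in the work of R. Hamilton \cite{H1} and of Lott \cite{L1,L2}, is whether blow--down limits are expanding solitons. In the absence of collapse they are Einstein, \cite{H2,FIN,FZZ}. With collapse, Lott \cite{L2} gave a positive answer when $n=3$ and $\diam(M,g(t))=O(\sqrt t)$, and R. Bamler \cite{Ba} showed that the type--III bound is automatic for $n=3$. Lott's proof rests on an entropy for flows with abelian local symmetry. In higher dimensions collapse produces nilpotent symmetry, possibly with singular orbits, and without a diameter bound the symmetry changes from place to place, \cite{CFG}. The homogeneous case was settled by C. B\"ohm and R. Lafuente \cite{BL1}. Flows and solitons with a given nilpotent symmetry have been studied by S. Gindi and J. Streets \cite{GS} and by Lafuente and A. Thompson \cite{LT}. To our knowledge the general problem has remained open for $n\ge4$.

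One step of our proof resembles the method used by M. Rimoldi and G. Veronelli \cite{RV}, after R. Schoen and S.--T. Yau \cite{SY}, to study the topology of solitons. They regard a weight $e^{-f}$ as the size of a fibre. They then obtain rigidity for maps into non--positively curved spaces by integrating against $e^{-f}$ a Bochner formula which involves $\Ric_f=\Ric+\Hess f$. Here the map is the Gram matrix of the collapsing directions, with values in the non--positively curved space $GL(m)/O(m)$. The weight comes from a \emph{conjugate heat flow}, that is, a family $\nu_t$, $t\ge0$, of probability measures whose densities are positive solutions of the conjugate heat equation. Such families exist: solve backwards from time $T$ and let $T\to\infty$.

\begin{thm}\label{thA}
Let $g(t)$ be a type--III Ricci flow on a closed manifold $M^n$, and let $\nu_t$ be a conjugate heat flow. For every $\varepsilon>0$ there are sets $\mathcal G_t\subset M$ with
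\[
\liminf_{T\to\infty}\frac1{\log T}\int_1^T\nu_t(\mathcal G_t)\,\frac{dt}t\ \ge\ 1-\varepsilon
\]
such that every blow--down limit taken along points $x_\kappa\in\mathcal G_{t_\kappa}$ is an expanding soliton. In particular, some blow--down limit of $g(t)$ is an expanding soliton.
\end{thm}

Under Lott's diameter assumption there are no exceptional points or times.

\begin{thm}\label{thB}
Let $g(t)$ be a type--III Ricci flow on a closed manifold $M^n$ with $\diam(M,g(t))=O(\sqrt t)$. Then every blow--down limit is an expanding soliton.
\end{thm}

The proof also determines the rates of collapse.

\begin{coro}\label{coC}
Under the assumptions of Theorem \ref{thB}, the limit
\[
v=\lim_{t\to\infty}\frac{\log\vol(M,g(t))}{\log t}
\]
exists and lies in a finite set of rational numbers depending only on $n$. Either $v=n/2$ and $M$ admits an Einstein metric of negative scalar curvature, or $v\le(n-1)/2$.
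\end{coro}

\begin{remark}{\rm
No symmetry of the flow and no regularity of the collapse is assumed. We do not prove that the limit in Theorem \ref{thB} is independent of the sequence, nor that the exceptional set in Theorem \ref{thA} can be removed.
}\end{remark}

In Section \ref{loops} we construct approximate Killing fields from short loops, and we show that counting loops recovers their Gram determinants. Section \ref{bochner} contains the Bochner formula and its equality case. Theorems \ref{thA} and \ref{thB} are proved in Sections \ref{entropy} and \ref{diameter}. Section \ref{context} gives examples and the proof of Corollary \ref{coC}.

\section{Short loops and relations between collapse and symmetry}\label{loops}

Put $g_s=e^{-s}g(e^s)$, so that $\partial_sg=-g-2\Ric$. From now on time means $s$, and $s$ is large. The letters $C,c$ denote positive constants depending only on $n$ and $K$. For vector fields and tensors in a chart, $O(\cdot)$ refers to the $C^k$ norm for each fixed $k$.

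A \emph{base point} is a pair $o=(x,s)$. Choose $\varrho$ so small that the exponential map of $g_s$ is a local diffeomorphism on $B_{100\varrho}\subset T_xM$. We pull everything back to this ball. There the metrics $g_{s'}$, $|s'-s|\le3$, are uniformly equivalent to the Euclidean one and have bounded derivatives. Set $\cC_o=B_\varrho\times(s-1,s+1)$.

We use the local fundamental pseudogroup, as in \cite{BK}. A geodesic loop at $x$ of length at most $10\varrho$ determines a map $\gamma:B_{50\varrho}\to B_{100\varrho}$ with $\exp_x\circ\,\gamma=\exp_x$. This map is an isometry for every $g_{s'}$. We call $\gamma$ a \emph{loop}, the identity included. Short loops can be composed and inverted. Put
\[
v_\gamma(z)=\gamma(z)-z,\qquad j(\gamma)=(v_\gamma(0),dv_\gamma(0))\in\rr^q,\qquad\|\gamma\|=|j(\gamma)|,
\]
where $q=n+n^2$. Both $\gamma$ and the identity solve the second order system satisfied by isometries, so Gronwall's lemma gives $v_\gamma=O(\|\gamma\|)$ on $B_{10\varrho}$. For loops of small norm, Taylor's formula then gives on $B_{5\varrho}$
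\begin{gather}
v_{\gamma\delta}=v_\gamma+v_\delta+O(\|\gamma\|\|\delta\|),\qquad \cL_{v_\gamma}g_{s'}=O(\|\gamma\|^2),\label{add}\\
v_{(\delta\gamma)^{-1}\gamma\delta}=[v_\delta,v_\gamma]+O\big(\|\gamma\|\|\delta\|(\|\gamma\|+\|\delta\|)\big).\label{comm}
\end{gather}
We identify $o'=(z,s')\in\cC_o$ with the base point $(\exp_xz,s')$. Short loops at $o'$ are represented by the same maps $\gamma$, with comparable norms. Their length at $o'$ is $|v_\gamma(z)|_{g_{s'}}(1+O(\|\gamma\|))$.

Let $N_o(r)$ be the number of loops at $o$ of length at most $2\varrho$ and norm at most $r$. Since $\|\gamma^{-1}\delta\|\le C|j(\gamma)-j(\delta)|$, the pigeonhole principle gives
\begin{equation}\label{doub}
N_o(2r)\le CN_o(r),\qquad\text{and hence}\qquad \log N_{o'}(r)=\log N_o(r)+O(1).
\end{equation}

Fix a small $r_0=r_0(n,K)$. Starting with $V_0=0$, let $\gamma_{k+1}$ be a loop of least norm among those with
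\[
0<\|\gamma\|\le r_0,\qquad\operatorname{dist}(j(\gamma),V_k)\ge\|\gamma\|/2,
\]
and let $V_{k+1}=V_k+\rr j(\gamma_{k+1})$. The process stops after at most $q$ steps. We make the choices measurably in $o$. Set
\[
\ell_k=\|\gamma_k\|,\qquad X_k=v_{\gamma_k}/\ell_k,\qquad a_k=2\log(r_0/\ell_k),
\]
with $\ell_k=r_0$ once the process has stopped. Thus $a_1\ge\dots\ge a_q\ge a_{q+1}=0$. The fields $X_k$ are bounded and independent of $s'$, and their $1$--jets at $0$ are uniformly independent. For $\xi\in V_k$, let $X_\xi$ be the linear combination of $X_1,\dots,X_k$ with $1$--jet $\xi$.

\begin{lemma}\label{equi}
There is $c_0>0$, independent of $r_0$, with the following property. Let $\ell_k\le r\le c_0\ell_{k+1}$ and $\eta=\ell_k/r+r$. For $\|\gamma\|<\ell_{k+1}$, let $\xi(\gamma)$ be the orthogonal projection of $j(\gamma)/r$ to $V_k$. Then:
\begin{itemize}
\item[(a)] for $\xi\in V_k$ with $|\xi|\le10$, there is a loop with $v_\gamma/r=X_\xi+O(\eta)$;
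\item[(b)] if $\|\gamma\|\le10r$, then $v_\gamma/r=X_{\xi(\gamma)}+O(\eta)$;
\item[(c)] there is $\mu$, comparable to $N_o(r)$, such that every convex subset $\Omega$ of the unit ball of $V_k$ satisfies $\#\{\gamma:\xi(\gamma)\in\Omega\}=\mu\,(|\Omega|+O(\sqrt\eta))$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $r\xi=\sum_{i\le k}m_ij(\gamma_i)+O(\ell_k)$ with integers $m_i$ such that $|m_i|\ell_i\le Cr$. Take $\gamma=\gamma_1^{m_1}\cdots\gamma_k^{m_k}$. By \eqref{add} and induction, the partial products have norm $O(r)$ and the total error is $O(r\sum|m_i|\ell_i)=O(r^2)$.

(b) Write $j(\gamma)/r=\xi(\gamma)+\xi^\perp$, and let $\delta$ be given by (a) for $-\xi(\gamma)$. Then $j(\gamma\delta)/r=\xi^\perp+O(\eta)$ and $\|\gamma\delta\|<\ell_{k+1}$. The definition of $\ell_{k+1}$ gives $|\xi^\perp|\le|\xi^\perp|/2+O(\eta)$. Hence $\|\gamma\delta\|=O(\eta r)$, and \eqref{add} gives the claim.

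(c) Note that $\|\gamma\|\le2r|\xi(\gamma)|$ whenever $\|\gamma\|<\ell_{k+1}$. Let $F$ be a Lipschitz function on $V_k$ supported in $\{|\xi|\le3\}$. Multiplication by the loop from (a) permutes the short loops, so for $|e|\le3$
\[
\sum_\gamma F(\xi(\gamma)+e)=\sum_\gamma F(\xi(\gamma))+O\big(\eta\operatorname{Lip}(F)N_o(r)\big).
\]
Fix an even function $F_0\ge0$ of this kind, positive on the closed unit ball and of integral one. Let $\mu=\sum F_0(\xi(\gamma))$, which is comparable to $N_o(r)$ by \eqref{doub}. Apply the last estimate to both sides of
\[
\int\sum_\gamma F(\xi(\gamma)+e)F_0(e)\,de=\int F(e)\sum_\gamma F_0(\xi(\gamma)-e)\,de .
\]
This gives $\sum F(\xi(\gamma))=\mu(\int F+O(\eta\operatorname{Lip}F))$. Now bound the indicator function of $\Omega$ above and below by functions with Lipschitz constant $\eta^{-1/2}$.
\end{proof}

By (b) and (c), $N_o(r)/N_o(r/2)=2^k+O(\sqrt\eta)$. These errors are summable over dyadic scales, and \eqref{doub} covers the boundedly many remaining scales. Therefore
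\begin{equation}\label{count}
2\log N_o(r_0e^{-\rho/2})=\sum_i(a_i-\rho)_++O(1)\qquad(\rho\ge0).
\end{equation}
Since $a_1+\dots+a_k=\min_{\rho\ge0}\big(k\rho+\sum_i(a_i-\rho)_+\big)$, we get from \eqref{doub}
\begin{equation}\label{lip}
a_i(o')=a_i(o)+O(1)\quad(o'\in\cC_o),\qquad\text{and so}\qquad a_1(x,s)\le Cs .
\end{equation}

In what follows $L_0=L_0(n,K)$ is a large constant.

\begin{lemma}\label{bracket}
Let $L\ge L_0$. Suppose that $k=0$ or $a_k-a_{k+1}\ge L$, and that $a_{k+1}\le a_j+a_l$. Then $[X_j,X_l]=X_\xi+O(e^{-L/4}+\ell_j+\ell_l)$ for some $\xi\in V_k$ with $|\xi|\le C$.
\end{lemma}

\begin{proof}
The commutator $\delta$ of $\gamma_j$ and $\gamma_l$ satisfies $\|\delta\|\le C\ell_j\ell_l\le Cr_0\ell_{k+1}\le c_0\ell_{k+1}$. If $\delta$ is trivial, as it is for $k=0$, use \eqref{comm}. Otherwise let $r=\max(\|\delta\|,\sqrt{\ell_k\ell_{k+1}})$ and $m=\lfloor r/\|\delta\|\rfloor$. Then $v_{\delta^m}=mv_\delta+O(r^2)$, and Lemma \ref{equi}(b) gives $v_\delta/\|\delta\|=X_\xi+O(\ell_k/r+r)$. We conclude by \eqref{comm}.
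\end{proof}

On $\cC_o$ consider the Gram determinants $w_k=\det\big(g_{s'}(X_i,X_j)\big)_{i,j\le k}$.

\begin{lemma}\label{sub}
If $a_k-a_{k+1}\ge L_0$, then $|\{w_k<\delta\}|\le C\delta^c$ for all $\delta>0$. In particular $k\le n$ and $\|\log w_k\|_{L^1(\cC_o)}\le C$.
\end{lemma}

\begin{proof}
Take a sequence of base points with $a_k-a_{k+1}\to\infty$. Along a subsequence the metrics converge to a normalized Ricci flow, and $X_1,\dots,X_k$ converge to linearly independent Killing fields. We may assume that each gap $a_i-a_{i+1}$ is bounded or tends to infinity. For $j\le l\le k$, apply Lemma \ref{bracket} at the last index below $j$ with unbounded gap, or at $0$ if there is none. In the limit $[X_j,X_l]\in\operatorname{span}\{X_i:i<j\}$. So the fields span a nilpotent Lie algebra.

Let $z$ be a point where their values span a space $\mathcal V$ of maximal dimension, and suppose that $X(z)=0$ for some $X$ in this algebra. Near $z$ the values form a subbundle, so $\nabla X(z)$ takes values in $\mathcal V$. On $\mathcal V$ it is induced by $-\operatorname{ad}X$. Thus $\nabla X(z)$ is nilpotent and skew--symmetric, hence zero, and $X=0$. This shows that the limit of $w_k$ does not vanish identically at any time.

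Time slices of a Ricci flow are real analytic, \cite{Ko}, and so are their Killing fields. Hence the limit of $w_k$ vanishes to finite order in space at every point. By compactness there are $L_0$, $m_0$ and $c$ such that $\max_{|\alpha|\le m_0}|\partial_z^\alpha w_k|\ge c$ on $\overline{\cC_o}$ whenever $a_k-a_{k+1}\ge L_0$. The claim follows by applying, on short segments, the elementary sublevel set estimate: if $|F^{(m)}|\ge1$ on an interval, then $|\{|F|<\delta\}|\le C_m\delta^{1/m}$.
\end{proof}

The functions $w_k$ depend on $o$. The next lemma compares them with functions defined on all of $M$. For $r\le r_0$ and $\Lambda\ge2$, let $N_o(r,\Lambda)$ be the number of loops at $o$ of length at most $r$ and norm at most $\Lambda r$. By \eqref{doub},
\begin{equation}\label{rough}
\log N_{o'}(r,\Lambda)=\log N_o(r)+O(\log\Lambda)\qquad(o'\in\cC_o).
\end{equation}

\begin{lemma}\label{pot}
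Let $A=2n+5$. Suppose that $a_k-a_{k+1}\ge L_0$, $\Lambda\ge C$ and $\Lambda^A\ell_k\le r\le\Lambda^{-A}\ell_{k+1}$. Then there is a constant $\omega=a_1+\dots+a_k+O(1)$ such that
\[
\int_{\cC_o}\big|2\log\big(r^{-k}N_{o'}(r,\Lambda)\big)+\log w_k(o')-\omega\big|\,do'\le C\Lambda^{-c}.
\]
The same holds if $r$ and $\Lambda$ vary with $s'$ within bounded factors.
\end{lemma}

\begin{proof}
Choose $R$, comparable to $\Lambda r$ and independent of $s'$, so that every loop counted has $\|\gamma\|\le R$. Apply Lemma \ref{equi} at scale $R$, where $\eta\le C\Lambda^{1-A}$. The length of $\gamma$ at $o'$ is $R(|X_{\xi(\gamma)}(o')|+O(\eta))$.

Suppose that $w_k(o')\ge\Lambda^{-1}$. Then $|X_\xi(o')|\ge c\Lambda^{-1/2}|\xi|$. So a loop with $\|\gamma\|\le R$ and length at most $r$ has norm $O(\Lambda^{1/2}r)$, and it is counted. The ellipsoid $\{|X_\xi(o')|\le r/R\}$ has volume $c_o(r/R)^kw_k^{-1/2}$, where $c_o$ depends only on $o$ and is comparable to $1$. By Lemma \ref{equi}(c),
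\[
N_{o'}(r,\Lambda)=\mu c_o(r/R)^kw_k^{-1/2}\big(1+O(\Lambda^{-1})\big).
\]
Take $\omega=2\log(\mu c_oR^{-k})$, which has the stated size by \eqref{count}. On $\{w_k<\Lambda^{-1}\}$ the integrand is at most $C\log\Lambda+|\log w_k|$ by \eqref{rough}, and Lemma \ref{sub} applies.
\end{proof}

\section{A weighted Bochner formula and vanishing results}\label{bochner}

Let $X_1,\dots,X_m$ be pointwise independent vector fields on a Riemannian manifold, with Gram determinants $w_k$. Given weights $\ph_1\ge\dots\ge\ph_m>\ph_{m+1}=0$, set
\[
b=\sum_k(\ph_k-\ph_{k+1})\log w_k,\qquad P=\sum_k(\ph_k-\ph_{k+1})\Pi_k,
\]
where $\Pi_k$ is the orthogonal projection to the span of $X_1,\dots,X_k$. The non--zero eigenvalues of $P$ are the $\ph_i$. We identify $P$ with a symmetric $2$--tensor.

At a given point we make the $X_i$ orthonormal by a triangular change with constant coefficients. This preserves $P$ and changes $b$ by a constant. Let $\cH$ be the orthogonal complement of the fields. At that point put $A_i=\nabla X_i$, $I_{ij}=(A_iX_j)^{\cH}$ and $c_{jl}^i=\ip{[X_j,X_l]}{X_i}$. Writing $A_i^{\cH}$ for the $\cH\times\cH$ block of $A_i$, define
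\[
\cQ=\sum_i\ph_i|A_i^{\cH}|^2+\sum_{i,j}|\ph_i-\ph_j|\,|I_{ij}|^2+\frac14\sum_{i,j,l}(\ph_i-\ph_j-\ph_l)_+(c_{jl}^i)^2\ \ge0 .
\]

\begin{proposition}\label{exact}
Suppose that the $X_i$ are Killing fields, that $X_if=0$, and that
\begin{equation}\label{filt}
[X_j,X_l]\in\operatorname{span}_\rr\{X_i:\ph_i\ge\ph_j+\ph_l\}.
\end{equation}
Write $\Delta_f=\Delta-\ip{\nabla f}{\nabla\,\cdot\,}$. Then
\begin{equation}\label{boch}
\ip{\nabla f}{\nabla b}=2\ip{\Hess f}P,\qquad\tfrac12\Delta_fb+\ip{\Ric_f}P=\cQ .
\end{equation}
If $\cQ\equiv0$, then near each point there is a vector field $W_0$ with $\cL_{W_0}g=2P$.
\end{proposition}

\begin{proof}
At the chosen point $\nabla b=\sum\ph_i\nabla|X_i|^2$. For a Killing field $X$ with $Xf=0$ we have $\Hess f(X,X)=\frac12\ip{\nabla f}{\nabla|X|^2}$. This proves the first identity.

Bochner's formula $\frac12\Delta|X_i|^2=|A_i|^2-\Ric(X_i,X_i)$ and the relation $\nabla\ip{X_i}{X_j}=-A_iX_j-A_jX_i$ give
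\begin{equation}\label{raw}
\tfrac12\Delta b+\ip{\Ric}P=\sum_i\ph_i|A_i|^2-\frac12\sum_{i,j}\min(\ph_i,\ph_j)\,|A_iX_j+A_jX_i|^2 .
\end{equation}
The blocks $A_i^\cH$ give the first term of $\cQ$. Since $I_{ij}$ is symmetric, the mixed blocks give $2\sum(\ph_i-\min(\ph_i,\ph_j))|I_{ij}|^2$, which is the second term. The remaining components are
\[
\ip{A_iX_j}{X_l}=\tfrac12(c_{ji}^l+c_{il}^j+c_{jl}^i),\qquad\ip{A_iX_j+A_jX_i}{X_l}=c_{il}^j+c_{jl}^i .
\]
By \eqref{filt}, $c_{jl}^i\ne0$ forces $\ph_i>\max(\ph_j,\ph_l)$. So each set of three indices carries at most one non--zero constant $c=c_{jl}^i$, up to sign. Its contribution to \eqref{raw} is
\[
\tfrac12c^2(\ph_i+\ph_j+\ph_l)-c^2(\ph_j+\ph_l)=\tfrac12c^2(\ph_i-\ph_j-\ph_l).
\]
This gives the third term and proves \eqref{boch}.

Suppose now that $\cQ\equiv0$. Since $A_i^\cH=0$, the distribution $\cH$ is integrable. Let $\Sigma$ be the leaf through the chosen point. Each point of $\Sigma$ defines an inner product on the Lie algebra spanned by the $X_i$, and hence an orthogonal splitting of its filtration by weights. For $Y\in\cH$ we have $Y\ip{X_i}{X_j}=-2\ip{I_{ij}}Y$, which vanishes if $\ph_i\neq\ph_j$. So this splitting is constant along $\Sigma$.

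The vanishing of the third term says that $X_i\mapsto\ph_iX_i$ is a derivation. Let $\delta_\lambda$ be the corresponding automorphisms of the local group $\mathcal N$ generated by the fields. A neighborhood of the point is identified with an open subset of $\mathcal N\times\Sigma$, and we set $\Theta_\lambda(y\cdot z)=\delta_\lambda(y)\cdot z$ for $y\in\mathcal N$, $z\in\Sigma$. Along $\Sigma$ we have $\Theta_\lambda^*g=g(e^{\lambda P}\cdot,e^{\lambda P}\cdot)$. The left side is $\mathcal N$--invariant because $\Theta_\lambda$ normalizes $\mathcal N$. The right side is invariant because the filtration consists of ideals. So the identity holds everywhere, and we take for $W_0$ the generator of $\Theta_\lambda$.
\end{proof}

\begin{remark}{\rm
The function $b$ is a Busemann function of $GL(m)/O(m)$ composed with the Gram matrix, and the second term of $\cQ$ reflects its convexity. Formulas of this type are not new. Orbit volume densities are used in this way by A. Naber and G. Tian \cite{NT}, and $b$ is modelled on the $\beta$--volume density of \cite{BL2}, where the weights come from geometric invariant theory. Our weights will instead be read off from the lengths of loops, which is what allows the collapse to vary.
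}\end{remark}

We return to the flow. Write the conjugate heat flow at time $s$ as $d\nu_s=u\,dV_{g_s}$ with $u=e^{-f}$, and set
\[
D=g+2\Ric_f,\qquad\cT=\partial_s-\nabla f .
\]
With $S$ the scalar curvature we have $\partial_su=-\Delta u+(S+\frac n2)u$, and hence
\begin{equation}\label{transp}
\frac d{ds}\int F\,d\nu_s=\int\cT F\,d\nu_s,\qquad\cT f=-\tfrac12\tr D .
\end{equation}
For $o=(x,s)$ let $\bar u=u(x,s-2)$, so that $\int_M\bar u\,dV_{g_s}\le C$. The parabolic Harnack inequality and interior estimates give $u=O(\bar u)$ on $B_{10\varrho}\times[s-1,s+1]$. Since $u\circ\gamma_i=u$, we also have $X_iu=O(\ell_i\bar u)$. A positive function $F$ on $[-c,c]$ satisfies $F'(0)^2\le CF(0)\sup(|F'|+|F''|)$. Applying this along coordinate lines and along integral curves of $X_i$, we get on $\cC_o$
\begin{equation}\label{ubar}
u\,(1+|\nabla f|^2+|D|)\le C\bar u,\qquad u\,(X_if)^2\le C\ell_i\bar u .
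\end{equation}

We call a sequence $\ph_1\ge\dots\ge\ph_q\ge\ph_{q+1}=0$ \emph{$L$--admissible at $o$} if
\begin{itemize}
\item[(i)] $\ph_k>\ph_{k+1}$ implies $a_k-a_{k+1}\ge L$;
\item[(ii)] $\ph_j,\ph_l>0$ and $a_i>a_j+a_l$ imply $\ph_i\ge\ph_j+\ph_l$.
\end{itemize}
We always assume $\ph_1\le C$. We let $d\in(0,1]$ be a lower bound for the non--zero differences $\ph_k-\ph_{k+1}$, and we assume that $dL$ is large. The fields $X_1,\dots,X_m$ of Section \ref{loops} with positive weight then define $b$, $P$ and $\cQ$ almost everywhere on $\cC_o$, by Lemma \ref{sub}. All three are zero if $m=0$. Let $\cQ^*$ be equal to $\cQ$ on $\{b>-c_1dL\}$ and to zero elsewhere, where $c_1=c_1(n,K)$ is small.

\begin{proposition}\label{weak}
Let $\ph$ be $L$--admissible at $o$. Let $\zeta\ge0$ have compact support in $\cC_o$, with $\|\zeta\|_{C^2}\le C$. Then, with integrals taken against $d\nu_{s'}ds'$,
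\begin{align}
\int\zeta\,\big(\ip DP-\tr P-2\cQ^*\big)&\ge-\int b\,\Delta_f\zeta-Ce^{-cdL}\bar u,\label{w1}\\
\int\zeta\,\ip DP&=\int b\,\cT\zeta+O(e^{-cdL}\bar u).\label{w2}
\end{align}
\end{proposition}

\begin{proof}
Put $\eta=e^{-L/4}$. By (i), $\ell_i\le\eta$ for $i\le m$. Thus $\cL_{X_i}g=O(\eta)$ and $X_iu=O(\eta\bar u)$. For $j,l\le m$, let $k$ be the number of indices with $\ph_i\ge\ph_j+\ph_l$. By (i) and (ii), Lemma \ref{bracket} applies to $k$. So \eqref{filt} holds up to $O(\eta)$.

The proof of \eqref{boch} is pointwise algebra in these relations and their first derivatives. The coefficients which orthonormalize the fields are $O(w_m^{-1/2})$. For the terms containing $f$ we use $u\Hess f=-\Hess u+u\,df\otimes df$ and \eqref{ubar}. Since also $\partial_sb=-\ip{g+2\Ric}P$, we obtain
\begin{equation}\label{approx}
u\,\big|\Delta_fb+\ip DP-\tr P-2\cQ\big|+u\,\big|\cT b+\ip DP\big|\le C\eta\,w_m^{-C}\,\bar u .
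\end{equation}

Let $T=c_1dL$ and $b^T=\max(b,-T)$. As $cw_m\le w_k\le C$ for $k\le m$, we have
\[
\ph_1\log(cw_m)\le b\le\ph_m\log w_m+C .
\]
On $\{b>-T\}$ this gives $w_m\ge e^{-2c_1L}$. For small $c_1$ the right side of \eqref{approx} is therefore at most $Ce^{-L/8}\bar u$ there. On $\{b\le-T\}$ we have $w_m\le Ce^{-cT}$. By Lemma \ref{sub}, the measure of this set and $\|b^T-b\|_{L^1}$ are at most $Ce^{-cT}$.

The function $b^T$ is locally Lipschitz. In the sense of distributions,
\[
\Delta_fb^T\ge1_{\{b>-T\}}\Delta_fb,\qquad\cT b^T=1_{\{b>-T\}}\cT b .
\]
Test these relations against $\zeta$, and use \eqref{transp} and \eqref{ubar}.
\end{proof}

We now fix the test function. Let $\chi\in C_c^\infty(-1,1)$ and a radial $\psi\in C_c^\infty(B_\varrho)$ be non--negative, positive at the origin and of Euclidean integral one. Write $dV_{g_s}=J\,dz$ in the chart at $o$, and set
\[
\zeta_o(z,s')=\chi(s'-s)\frac{\psi(z)}{J(z)},\qquad
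\mathfrak d(o)=\frac1{\bar u}\int_{\cC_o}\zeta_o\big(|D-P|^2+\cQ^*\big)\,d\nu_{s'}ds' .
\]

\begin{lemma}\label{limit}
Consider a sequence of base points with $s\to\infty$, carrying admissible weights with $dL\to\infty$. If $\bar u/u(o)$ is bounded and $\mathfrak d(o)\to0$, then every blow--down limit along the sequence is an expanding soliton.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $m$ is constant and the metrics, the fields, the weights and $u/\bar u$ converge. The limit of $u/\bar u$ is positive near the centre, and we write it there as $e^{-f}$. The fields with positive limit weight satisfy the hypotheses of Proposition \ref{exact} exactly.

Consider the open set where $\zeta_o$, $w_m$ and $u/\bar u$ have positive limits. It meets the central time slice, by Lemma \ref{sub}. On this set, $\mathfrak d\to0$ and \eqref{approx} give in the limit
\[
D=P,\qquad\tfrac12\Delta_fb+\ip{\Ric_f}P=0 .
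\]
By Proposition \ref{exact}, $P=\frac12\cL_{W_0}h$ locally. Thus $W=\nabla f-\frac12W_0$ solves \eqref{sol} on a non--empty open subset of $B_\varrho$.

As for Killing fields, \eqref{sol} implies a linear system which expresses the derivative of $(W,\nabla W)$ in terms of $(W,\nabla W)$ and the metric. Its coefficients are analytic. Integrating it along segments issuing from a point of the subset extends $W$ analytically to $B_\varrho$. Then \eqref{sol} holds on $B_\varrho$ by analyticity.
\end{proof}

\section{Entropy estimates}\label{entropy}

For a family of functions $F_o$ on the cylinders $\cC_o$, $o=(x,s)$, define
\[
\E_s[F]=\int_M\Big(\int_{\cC_o}F_o\,\zeta_o\,d\nu_{s'}ds'\Big)dV_{g_s}(x).
\]
The geodesic flow preserves the Liouville measure, so $\int_M\int F(\exp_xz)\psi(z)\,dz\,dV=\int_MF\,dV$. Hence, if $F$ is the pull--back of a function on space--time,
\begin{equation}\label{mean}
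\E_s[F]=\int\chi(s'-s)\int_MF\,d\nu_{s'}\,ds' .
\end{equation}
In particular $\E_s[1]=1$. Thus the $\zeta_o$ act as a partition of unity which is insensitive to collapse.

\begin{lemma}\label{glob}
Fix $s$, and suppose that every $o=(x,s)$ carries $L$--admissible weights, with the same $d$ and $L$. Let $\Phi$ be a locally bounded measurable function on space--time such that, for every $x$, the function $\Phi+b$ is within $\epsilon$ of a constant in $L^1(\cC_o)$. Then, up to errors $O(\epsilon+e^{-cdL})$,
\[
\frac d{ds}\E_s[\Phi]=\E_s[\ip DP]\ge\E_s[\tr P+2\cQ^*].
\]
\end{lemma}

\begin{proof}
The functions $\Delta_f\zeta_o$ and $\cT\zeta_o$ have integral zero. By \eqref{ubar} we may therefore replace $b$ by $-\Phi$ in \eqref{w1} and \eqref{w2}, at the cost of $O(\epsilon\bar u)$. Now integrate over $x$. The terms $\int\Phi\,\Delta_f\zeta_o$ integrate to zero, and the terms $-\int\Phi\,\cT\zeta_o$ integrate to $\frac d{ds}\E_s[\Phi]$. For smooth $\Phi$ this follows by integrating by parts and applying \eqref{mean} to $\Delta_f\Phi$ and $\cT\Phi$. The general case follows by approximation.
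\end{proof}

Fix a large $s_0$ and put $H(s)=\int_{s_0}^s\E_{s'}[|D|^2]\,ds'$. Up to a bounded term, $H$ is twice the expander entropy of \cite{FIN}.

\begin{lemma}\label{ent}
We have $H(s)=-2\E_s[f]+O(1)\le\E_s\big[\sum_ia_i\big]+O(1)$ as $s\to\infty$.
\end{lemma}

\begin{proof}
The function $y=\int\tr D\,d\nu_s$ is bounded, by \eqref{ubar}. Perelman's formula \cite{Pe} for the unnormalized flow is
\[
\frac d{dt}\int(S+|\nabla f|^2)\,d\nu=2\int|\Ric_f|^2d\nu .
\]
In our normalization it reads $y'=\int|D|^2d\nu_s-y$. By \eqref{transp}, $y=-2\frac d{ds}\int f\,d\nu_s$. This proves the equality.

Since $\nu$ has mass one, the Harnack inequality gives $u(x,s)\vol B(x,\varrho)\le C$. The multiplicity of $\exp_x$ on $B_\varrho$ is at most the number of loops of length at most $2\varrho$, which is at most $CN_o(r_0)$ by \eqref{doub}. So \eqref{count} gives
\[
-2f\le-2\log\vol B(x,\varrho)+C\le\sum_ia_i+C .
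\]
We conclude by \eqref{lip}.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thA})]
\textbf{Step a.} We choose weights close to $a_i/s$. Let $L=s^{2/3}$, and let $\hat a_k$ be the sum of those gaps $a_i-a_{i+1}$, $i\ge k$, which are at least $L$. Then $0\le a_k-\hat a_k\le qL$. Put
\[
\ph_k=(\hat a_k-qL)/s\quad\text{if }\hat a_k\ge(q+1)L,\qquad\ph_k=0\quad\text{otherwise}.
\]
Condition (i) is clear. If $a_i>a_j+a_l$, then $\hat a_i-qL\ge(\hat a_j-qL)+(\hat a_l-qL)$, which gives (ii). The weights are bounded by \eqref{lip}. We have $s\ph_k=a_k+O(s^{2/3})$, and we may take $d=s^{-1/3}$, so that $dL=s^{1/3}$.

\textbf{Step b.} Define on space--time
\[
\Phi(x,s)=\int_0^\infty2\log N_{(x,s)}(r_0e^{-\rho/2},s)\,d\rho .
\]
On $\cC_o$ the integrand vanishes for $\rho>a_1+C\log s$. By \eqref{count} and \eqref{rough},
\begin{equation}\label{size}
\Phi=\tfrac12\sum_ia_i(o)^2+O(s\log s)\qquad\text{on }\cC_o .
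\end{equation}
Let $\ph_k>\ph_{k+1}$ and $a_{k+1}+C\log s<\rho<a_k-C\log s$. By Lemma \ref{pot}, the integrand is then $-\log w_k$ plus a constant, up to $O(s^{-c})$ in $L^1(\cC_o)$. These values of $\rho$ fill an interval of length $s(\ph_k-\ph_{k+1})+O(s^{2/3})$. The remaining relevant values have measure $O(s^{2/3})$, and for them the integrand oscillates by $O(\log s)$. Hence, for some $\theta\in(0,1/3)$, the function $\Phi/s+b$ is within $O(s^{-\theta})$ of a constant in $L^1(\cC_o)$.

\textbf{Step c.} Set
\[
Y=\E_s[\Phi],\qquad\alpha=\E_s[\tr P],\qquad\beta=\E_s[|P|^2],\qquad\sigma=\E_s[\ip DP].
\]
At each fixed time $s$ apply Lemma \ref{glob} to the constant multiple $\Phi/s$ of $\Phi$. Together with \eqref{size} and Lemma \ref{ent}, this gives, up to errors $O(s^{-\theta})$,
\[
Y'/s=\sigma\ge\alpha+2\E_s[\cQ^*],\qquad2Y/s^2=\beta,\qquad H/s\le\alpha .
\]
Let $Z(s)=\int_{s_0}^s\E_{s'}[|D-P|^2]\,ds'$. Since $(2Y/s)'=2\sigma-\beta+O(s^{-\theta})$,
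\begin{equation}\label{Z}
0\le Z=H-2Y/s+O(s^{1-\theta})\le s(\alpha-\beta)+O(s^{1-\theta}).
\end{equation}
Consequently
\[
\Big(\frac Y{s^2}\Big)'=\frac{\sigma-\beta}s+O(s^{-1-\theta})\ge\frac Z{s^2}+\frac{2\E_s[\cQ^*]}s-O(s^{-1-\theta}).
\]
The function $Y/s^2$ is bounded, and $\int_{s_0}^\infty Zs^{-2}ds=\int_{s_0}^\infty Z's^{-1}ds$. Thus
\begin{equation}\label{fin}
\int_{s_0}^\infty\mathfrak e(s)\,\frac{ds}s<\infty,\qquad\mathfrak e(s)=\E_s\big[|D-P|^2+\cQ^*\big]=\int_M\mathfrak d\,\bar u\,dV_{g_s}.
\end{equation}

\textbf{Step d.} Choose $\delta(s)\to0$ so slowly that $\int^\infty\mathfrak e/(s\delta)\,ds<\infty$. By Kronecker's lemma, the mean of $\mathfrak e/\delta$ over $[s_0,s]$ tends to zero. For $t=e^s$ let
\[
\mathcal G_t=\{x:\ \mathfrak d(x,s)\le\delta(s),\ \ \bar u\le C\varepsilon^{-1}u(x,s)\},
\]
where $C\ge\int\bar u\,dV$. Since $u\le C\bar u$, the complement of $\mathcal G_t$ has $\nu$--measure at most $C\mathfrak e/\delta+\varepsilon$. Lemma \ref{limit} completes the proof.
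\end{proof}

\section{Diameter assumptions}\label{diameter}

In this section $\diam(M,g_s)$ is bounded, and constants may depend on the flow. By \eqref{lip}, $a_i(x,s)=a_i(s)+O(1)$, where $a(s)\in\rr^q$ is computed at a fixed point of $M$. By the Harnack inequality, $u$ and $\bar u$ are comparable to $1/\vol(M,g_s)$. We write $\mathbf 1=(1,\dots,1)\in\rr^q$.

\begin{proof}[Proof (of Theorem \ref{thB})]
\textbf{Step a.} Call a sequence $s_\kappa\to\infty$ \emph{good} if $\mathfrak e(s_\kappa)\to0$. Pass to a subsequence of a good sequence so that $a(s_\kappa)/s_\kappa$ converges to some $p\in\rr^q$. We may also assume that each of the linear forms
\[
\pm a_i,\qquad a_i-a_j,\qquad a_i-a_j-a_l
\]
either stays bounded below or tends to $-\infty$. Let $\cK\subset\rr^q$ be the cone on which all the forms of the first kind are non--negative. Then $p\in\cK$.

Fix $\ph\in\cK$. It is $L_\kappa$--admissible at every $(x,s_\kappa)$, for some $L_\kappa\to\infty$. Let $P_\ph$ be the associated tensor, and keep the notation $P$ for the tensor of Section \ref{entropy}. Put
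\begin{equation}\label{Phi}
\Phi_\ph(o)=\sum_k(\ph_k-\ph_{k+1})\,2\log\big(r_k^{-k}N_o(r_k,\Lambda)\big),
\end{equation}
where $r_k=r_0\exp(-(a_k(s_\kappa)+a_{k+1}(s_\kappa))/4)$ and $\Lambda=e^{L_\kappa/(8A)}$. Lemmas \ref{pot} and \ref{glob} give $\E_{s_\kappa}[\ip D{P_\ph}]\ge\ip{\mathbf 1}\ph-o(1)$. On the other hand $\E_{s_\kappa}[|D-P|^2]\to0$. Moreover $\ip P{P_\ph}\to\ip p\ph$, because the two tensors are diagonal in the same frame. Therefore
\begin{equation}\label{cone}
\ip{p-\mathbf 1}\ph\ge0\qquad\text{for all }\ph\in\cK .
\end{equation}
By \eqref{Z}, $|p|^2\le\ip{\mathbf 1}p$. Hence
\begin{equation}\label{pp}
|p|^2=\ip{\mathbf 1}p,
\end{equation}
and $p$ is the point of $\cK$ nearest to $\mathbf 1$. There are finitely many possible cones, all rational. So $p$ lies in a finite set $\mathcal P\subset\mathbb Q^q$ which depends only on $n$.

By \eqref{cone} and Farkas' lemma, $p-\mathbf 1$ is a non--negative combination of the forms which define $\cK$. These are bounded below on $a(s_\kappa)$, so
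\begin{equation}\label{upper}
\sup_\kappa\,\ip{\mathbf 1-p}{a(s_\kappa)}<\infty .
\end{equation}

\textbf{Step b.} By \eqref{fin}, for every sequence $s'_\kappa\to\infty$ there is a good sequence with $s_\kappa/s'_\kappa\to1$. Also $|a(s)-a(s')|\le C(1+|s-s'|)$ by \eqref{lip}. So $a(s)/s$ accumulates only on $\mathcal P$, and its oscillation on unit intervals tends to zero. Since $\mathcal P$ is finite, $a(s)/s$ converges to a single point $p$.

\textbf{Step c.} From now on we use the constant weights $p$ to define $P$, $\cQ^*$ and $\mathfrak d$. Since $a(x,s)=sp+o(s)$, these weights are $cs$--admissible at every $(x,s)$ with $s$ large. Define $\Phi_p$ for all large times by \eqref{Phi}, with
\[
r_k=r_0\exp\big(-s(p_k+p_{k+1})/4\big),\qquad\Lambda=e^{c's},
\]
and $c'$ small. By Lemma \ref{pot}, Lemma \ref{glob} applies with errors $O(e^{-cs})$. Using \eqref{pp} we get
\begin{align*}
\frac d{ds}\big(H-\E_s[\Phi_p]\big)&=\E_s\big[|D-P|^2+\ip DP-\tr P\big]+O(e^{-cs})\\
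&\ge\E_s\big[|D-P|^2+2\cQ^*\big]-O(e^{-cs}).
\end{align*}
By Lemmas \ref{sub} and \ref{pot}, $\E_s[\Phi_p]=\ip p{a(s)}+O(1)$. Lemma \ref{ent} then gives
\[
H-\E_s[\Phi_p]\le\ip{\mathbf 1-p}{a(s)}+O(1).
\]
By \eqref{upper}, the right side is bounded above along a sequence of times tending to infinity. We conclude that
\begin{equation}\label{fin2}
\int^\infty\E_s\big[|D-P|^2+\cQ^*\big]\,ds<\infty .
\end{equation}

\textbf{Step d.} Let $(x_\kappa,s_\kappa)$ be any sequence with $s_\kappa\to\infty$. By \eqref{fin2} there are times $s'_\kappa=s_\kappa+o(1)$ at which the mean value of $\mathfrak d$ over $M$ tends to zero. By the Bishop--Gromov inequality, a ball of fixed radius contains a definite fraction of the volume. So there are points $x'_\kappa$ at distance $o(1)$ from $x_\kappa$ with $\mathfrak d(x'_\kappa,s'_\kappa)\to0$. The two sequences have the same blow--down limits, and Lemma \ref{limit} applies.
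\end{proof}

\section{Geometric context and applications}\label{context}

The solitons found above have a particular form. On the open set considered in Lemma \ref{limit} they satisfy
\begin{equation}\label{shape}
\Ric_f+\tfrac12h=\tfrac12P .
\end{equation}
Here $P$ is induced by a positive derivation of a nilpotent algebra of Killing fields, and the distribution orthogonal to these fields is integrable.

Suppose that all the positive weights equal $1$. Then the algebra is abelian, and the restriction of $\Ric_f$ to the orbits is $-\frac12\tau_fG$. Here $G$ is the Gram matrix and $\tau_fG=\Delta_fG-\nabla G\,G^{-1}\nabla G$ is its $f$--tension field. So \eqref{shape} says in particular that $G$ is an $f$--harmonic map, in the sense of \cite{RV}, into $GL(m)/O(m)$. This is the situation of the harmonic--Einstein equations of \cite{L2}. For the structure of solitons with nilpotent symmetry over a closed base, see \cite{LT}.

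\begin{remark}{\rm
Unequal weights already occur for a locally homogeneous flow on a three--dimensional Heisenberg nilmanifold. There $g(t)$ is of order $t^{-1/3}$ on the centre and of order $t^{1/3}$ in the other two directions. The non--zero weights are $(\frac43,\frac23,\frac23)$, and both sides of \eqref{pp} equal $\frac83$. The limit soliton is not of gradient type, so the term $P$ in \eqref{shape} cannot be absorbed into $f$.
}\end{remark}

\begin{proof}[Proof (of Corollary \ref{coC})]
Since $u$ is comparable to $1/\vol(M,g_s)$, Lemma \ref{ent} gives $H(s)=-2\log\vol(M,g_s)+O(1)$. By \eqref{fin2}, $H(s)/s\to|p|^2$. Hence
\[
v=\tfrac12\big(n-|p|^2\big),\qquad p\in\mathcal P .
\]

Take a good sequence as in Step a of the proof of Theorem \ref{thB}. If $a_1(s_\kappa)$ is bounded, then $p=0$ and the metrics $g_{s_\kappa}$ do not collapse. Up to diffeomorphisms, a subsequence converges to a metric $h$ on $M$ with $\Ric_f=-\frac12h$. A closed expanding soliton is Einstein, \cite{H1,Pe}, so the first alternative holds.

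If $a_1(s_\kappa)\to\infty$, let $\ph_i=1$ when $a_1(s_\kappa)-a_i(s_\kappa)$ is bounded, and $\ph_i=0$ otherwise. Then $\ph\in\cK$. Indeed, if $a_i-a_j-a_l$ is bounded below and $\ph_j=1$, then $\ph_i=1$ and $a_l$ is bounded, so that $\ph_l=0$; the other conditions are immediate. Now \eqref{cone} gives $p_1\ge1$, and so $v\le(n-1)/2$.
\end{proof}

\begin{remark}{\rm
The gap in Corollary \ref{coC} is sharp. The product of a circle with a closed Einstein manifold of negative scalar curvature has $v=(n-1)/2$.
}\end{remark}

\end{document}
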